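\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem*{ass}{Assumption (A)}

\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\frD}{\mathfrak D}
\newcommand{\frd}{\mathfrak d}
\newcommand{\bfD}{\mathbf D}
\newcommand{\bfE}{\mathbf E}
\newcommand{\bfP}{\mathbf P}
\newcommand{\bfT}{\mathbf T}
\newcommand{\sfB}{\mathsf B}
\newcommand{\sfm}{\mathsf m}
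\newcommand{\sfp}{\mathsf p}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Cl}{\operatorname{Cl}_\infty}

\begin{document}

\title[The disorder transition for stretched polymers]{Crossing random walks and stretched polymers:\\ a sharp transition from weak to strong disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a nearest-neighbor polymer in $\bbZ^{d+1}$, $d\ge3$, which crosses a nonnegative i.i.d.\ potential from the origin to a distant coordinate hyperplane. Its weak disorder regime has so far been accessible only through second moment estimates at very high temperature. We prove that the following alternative holds at every temperature and for every law of the potential, with traps and zero killing rate allowed. Either the quenched Lyapunov exponent is strictly larger than the annealed one, or the ratio of the two partition functions has a nondegenerate limit, almost surely and in $L^p$ for $p<1+2/d$. In the second case the polymer satisfies an invariance principle in almost every environment in which it is defined. The transition points belong to the second case, and at these points the exponent $1+2/d$ is optimal.
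\end{abstract}

\maketitle

\section{Notation and results}

We write the sites of $\bbZ^{d+1}$ as $z=(x,n)$, with $x\in\bbZ^d$, and call $n$ the \emph{level} of $z$. Let $\cL_n$ be the set of sites of level $n$. Let $\cD_N$ be the family of nearest-neighbor paths $\gamma=(\gamma_0,\dots,\gamma_{|\gamma|})$ which start at the origin and are stopped on first reaching $\cL_N$. These paths may backtrack and intersect themselves. Given i.i.d.\ copies $V(z)$ of a random variable $V$, a path has the weight\footnote{As in \cite{Ze}, we charge the first site of a path and not the last one.}
\[
W(\gamma)=\exp\Bigl\{-\lambda|\gamma|-\beta\sum_{i=0}^{|\gamma|-1}V(\gamma_i)\Bigr\}.
\]
The following assumption is in force throughout.

\begin{ass}
$d\ge3$, $\beta>0$, $\lambda\ge\lambda_0:=\log(2d+2)$, and $V$ takes values in $[0,\infty]$ and is not a.s.\ constant.
\end{ass}

The quenched and annealed partition functions, and the annealed Lyapunov exponent, are
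\[
\frD_N=\sum_{\gamma\in\cD_N}W(\gamma),\qquad \bfD_N=\bbE\frD_N,\qquad
\xi=-\lim_{N\to\infty}\frac1N\log\bfD_N .
\]
When $\frD_N>0$, the polymer measure is $\mu_N^\omega(\gamma)=W(\gamma)/\frD_N$. We denote by $\Cl$ the infinite cluster of $\{z:V(z)<\infty\}$, or the empty set if there is none. There is a.s.\ at most one such cluster \cite{BK}.

Sznitman \cite{Sz} conjectured that the quenched and annealed exponents agree for weak potentials in high dimensions. Flury \cite{Fl} and Zygouras \cite{Zy1} proved this for $\lambda>\lambda_0$ and small $\beta$. In the same regime, Ioffe and Velenik \cite{IV} showed that $\frD_N/\bfD_N$ converges and that the endpoint is diffusive in probability. They later obtained an almost sure central limit theorem for polymers of fixed length \cite{IVclt}. All these results are perturbative and rest on $L^2$ estimates; see \cite{Io} for an account. In the opposite direction, Zygouras \cite{Zy2} proved, for $\lambda>\lambda_0$ and $\bbE V^2<\infty$, that the exponents differ at large $\beta$ if $0\in\operatorname{supp}V$ and $\bbP(V=0)$ is below the site percolation threshold. The problem of treating the whole weak disorder regime was posed in \cite[Section 1.1]{IV}, together with that of obtaining almost sure diffusivity and an invariance principle. We solve these problems here.

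Our first result shows that the equality of the Lyapunov exponents, which is the least one could mean by weak disorder, already forces the ratio of the partition functions to converge to a nondegenerate limit.

\begin{bigthm}\label{thmA}
Exactly one of the following two statements holds.
\begin{itemize}
\item[(W)] The limit $\frd=\lim_{N}\frD_N/\bfD_N$ exists $\bbP$-a.s.\ and in $L^p$ for every $p<1+2/d$. Moreover $\bbE\frd=1$, and $\{\frd>0\}=\{0\in\Cl\}$ up to a null set.
\item[(S)] There is $c>0$ such that $\liminf_{N}\bigl(-\frac1N\log\frD_N\bigr)\ge\xi+c$, $\bbP$-a.s.
\end{itemize}
\end{bigthm}

We refer to (W) as weak disorder and to (S) as strong disorder. Let $X_k=X_k(\gamma)\in\bbZ^d$ be the transverse position of $\gamma$ at its first visit to $\cL_k$. Interpolate linearly in $k$, and set $X^{(N)}(t)=X_{Nt}/\sqrt N$ for $t\in[0,1]$.

\begin{bigthm}\label{thmB}
Assume \textup{(W)}. Then, $\bbP$-a.s.\ on $\{0\in\Cl\}$, the law of $X^{(N)}$ under $\mu_N^\omega$ converges weakly in $C([0,1],\bbR^d)$ to that of a Brownian motion $\sfB$ with covariance $\sigma^2\mathrm{Id}$. The constant $\sigma^2>0$ is that of the annealed model. Furthermore, with $\mu_N^\omega$-probability tending to one, each portion of $\gamma$ between the first visits to two consecutive levels has diameter at most $N^{1/3}$.
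\end{bigthm}

The two regimes can also be told apart by the overlap $I_N=\sum_x\mu_N^\omega(X_N=x)^2$.

\begin{bigthm}\label{thmC}
Under \textup{(W)}, $\sum_NI_N<\infty$ a.s.\ on $\{0\in\Cl\}$. Under \textup{(S)}, if $\bbE V^2<\infty$, there is $c>0$ such that $\liminf_N\frac1N\sum_{n<N}I_n\ge c$ a.s.
\end{bigthm}

The second claim sharpens \cite[Theorem 2]{Zy2}, which gives $\limsup_N I_N>0$. Our last result describes the transition itself.

\begin{bigthm}\label{thmD}
Fix the law of $V$. The set of $(\lambda,\beta)$ for which \textup{(W)} holds is closed in $[\lambda_0,\infty)\times(0,\infty)$. At every point of its relative boundary, $\bbE(\frD_N/\bfD_N)^p$ grows exponentially in $N$ for every $p>1+2/d$.
\end{bigthm}

Thus the polymer is still diffusive at the transition. Since $1+2/d<2$, no argument based on bounded second moments can reach that point.

For directed polymers, diffusivity in probability throughout weak disorder is due to Comets and Yoshida \cite{CY}. The counterparts of Theorems \ref{thmA} and \ref{thmD} are due to Junk and Lacoin \cite{JL1,JL2}; for the exponent $1+2/d$ see also \cite{Ju,JL3}. As in \cite{Ju}, we consider the order $q$ beyond which moments of partition functions grow exponentially. Our proof that $q=1$ implies (S) follows the scheme of \cite{JL1}.

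The main task is to show that $q>1$ implies (W). The corresponding step in \cite{JL1,JL2} uses an exact two-replica computation. It also uses the strict inequality between the critical point and the $L^2$ critical point, which comes from work on the random walk pinning model \cite{BS,BT}. Neither is available for stretched polymers. We replace them by three estimates which only use inequalities between partition functions: a bound at stopping times (Lemma \ref{lem:stop}), a three-replica inequality (Lemma \ref{lem:three}) and a finite-size criterion (Lemma \ref{lem:crit}). The almost sure form of Theorem \ref{thmB} comes from a weighted overlap estimate (Lemma \ref{lem:energy}), which requires no rate of convergence in Theorem \ref{thmA}.

\subsection{Some open problems}

\subsubsection*{Monotonicity}
We do not prove that, for fixed $\lambda$, the values of $\beta$ satisfying (W) form an interval. This question is raised in \cite{Zy2}. Theorem \ref{thmD} applies to every transition point, however many there are.

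\subsubsection*{Other ensembles}
Like \cite{IV,Zy2}, we only treat coordinate hyperplanes. We expect the same results for other directions and for polymers of fixed length pulled by a force.

\subsection{A remark on notational conventions}
We write $a\lesssim b$ if $a\le Cb$. The constants $C,c\in(0,\infty)$ may change from line to line, and may depend on the model and on exponents which have been fixed. Distances and diameters are taken in the $\ell^1$ norm. The norm of $\ell^p(\bbZ^d)$ is $\|\cdot\|_p$, and $*$ is convolution on $\bbZ^d$. The shift of the environment by $z$ is $\theta_z$. In a concatenation $\gamma\circ\gamma'$, the path $\gamma'$ is translated to the endpoint of $\gamma$, and its weight is evaluated there. We set $0/0=0$ and $0^0=1$.

We shall use the inequality of von Bahr and Esseen \cite{vBE}: martingale differences satisfy $\bbE|\sum_i d_i|^p\le2\sum_i\bbE|d_i|^p$ for $1\le p\le2$. In particular, if $Y$ is a bounded function of independent variables, and changing the $i$th variable changes $Y$ by at most $c_i$, then
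\begin{equation}\label{eq:vbe}
\bbE|Y-\bbE Y|^p\le2\sum_ic_i^p,\qquad 1\le p\le2 .
\end{equation}

\section{Decomposition of partition functions}

\subsection{Bridges and links}
The variables $\eta_z=e^{-(\lambda-\lambda_0)-\beta V(z)}$ take values in $[0,1]$. Put $\sfm(\ell)=\bbE\eta_0^\ell$ and $\rho=\sfm(1)\in(0,1)$, so that $0<\sfm(\ell)\le\rho$ for $\ell\ge1$. With $\sfp(\gamma)=(2d+2)^{-|\gamma|}$ and $\ell_\gamma(z)=\#\{i<|\gamma|:\gamma_i=z\}$,
\[
W(\gamma)=\sfp(\gamma)\prod_z\eta_z^{\ell_\gamma(z)},\qquad
\bbE W(\gamma)=\sfp(\gamma)\prod_z\sfm(\ell_\gamma(z)).
\]
Note that $\sfp$ is a probability on each $\cD_n$. Let $\cF_n$ be generated by the $\eta_z$ with $z$ of level less than $n$.

A path in $\cD_n$ is said to have \emph{span} $n$. It is a \emph{bridge} if it never goes below level $0$, and $\cT_n$ is the set of bridges of span $n$. We call $k$ a \emph{cut level} of a path if the path reaches $\cL_k$ and never goes below $\cL_k$ afterwards.

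A \emph{link} $\zeta$ is an arbitrary finite path from $0$ to a site of $\cL_1$, followed by one upward step. Let $\zeta^\perp\in\bbZ^d$ be its transverse displacement, and let $r_i(\zeta)$ be the number of distinct sites of $\cL_i$ which it visits. Set
\[
\kappa(\zeta)=\sfp(\zeta)\rho^{r_1(\zeta)/2}.
\]
Let $0\le n\le N-2$. Cutting $\gamma\in\cD_N$ at its first visit to $\cL_n$, and again one step after its last visit to $\cL_{n+1}$, gives its \emph{decomposition at level $n$},
\begin{equation}\label{eq:dec}
\gamma=\alpha\circ\zeta\circ\gamma',\qquad \alpha\in\cD_n,\quad \zeta\text{ a link},\quad\gamma'\in\cT_{N-n-2}.
\end{equation}
In the weight of the link, keep just one factor $\eta_z$ for each visited site of $\cL_{n+1}$. This yields
\begin{equation}\label{eq:three}
W(\gamma)\le W(\alpha)\,Y_\zeta\,W(\gamma'),\qquad (\bbE Y_\zeta^2)^{1/2}\le\kappa(\zeta).
\end{equation}
The three factors depend on the levels below $n$, on level $n+1$, and on the levels from $n+2$ on, respectively. In particular they are independent.

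Given $K>0$ and $h\ge3$, call a link \emph{thin} if it leaves the slab of levels $(-h,h)$ and visits at most $Kh$ distinct sites before first doing so.

\begin{lem}\label{lem:link}
We have $\sum_\zeta\kappa(\zeta)\,r_0(\zeta)(\diam\zeta)^{3/4}<\infty$. For each fixed $K$, the $\kappa$-mass of thin links is $\lesssim e^{-c\sqrt h}$.
\end{lem}

\begin{proof}
Let $\zeta_j$ be a simple random walk run until its $j$th visit to $\cL_1$ and followed by an upward step. Writing $E$ for its expectation, we have for $F\ge0$
\[
\sum_\zeta\kappa(\zeta)F(\zeta)\le\sum_{j\ge1}E\bigl[\rho^{r_1(\zeta_j)/2}F(\zeta_j)\bigr].
\]
If $r_1(\zeta_j)\le\sqrt j$, the site of one of the first $j$ visits is visited at least $\sqrt j$ times. By transience and the strong Markov property, this has probability $\lesssim je^{-c\sqrt j}$. Hence $E\rho^{r_1(\zeta_j)}\lesssim e^{-c\sqrt j}$. Next, $r_0(\zeta_j)$ is dominated by a sum of $j$ geometric variables. The times between visits to $\cL_1$ have tails $O(t^{-1/2})$, so the diameters of the corresponding excursions have all moments of order less than $1$. Therefore $E(\diam\zeta_j)^{7/8}\lesssim j$. H\"older's inequality with exponents $14$, $14$, $7/6$ gives the first claim.

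The walk leaves the slab within $h^{3/2}$ steps with probability $\lesssim e^{-c\sqrt h}$. If it takes longer and visits at most $Kh$ sites, then one of its first $h^{3/2}$ positions is visited at least $c\sqrt h$ times. This also has probability $\lesssim e^{-c\sqrt h}$. The second claim follows by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Renewal analysis of the annealed model}
Let $\bfT_n=\sum_{\gamma\in\cT_n}\bbE W(\gamma)$. Concatenation, \eqref{eq:three} and Lemma \ref{lem:link} give
\[
\bfT_n\bfT_m\le\bfT_{n+m},\qquad \bfT_{n+m+2}\lesssim\bfT_n\bfT_m,\qquad \bfD_{n+2}\lesssim\bfT_n .
\]
Apply Fekete's lemma to the first two inequalities. It shows that $\xi$ exists, that $0\le\xi\le\log((2d+2)/\rho)$, and that
\begin{equation}\label{eq:ann}
c\le e^{\xi n}\bfT_n\le1,\qquad c\le e^{\xi n}\bfD_n\le C .
\end{equation}
For a path whose last site is $n$ levels above its first, put $w(\gamma)=e^{\xi n}W(\gamma)$ and $\bar w(\gamma)=\bbE w(\gamma)$. The scaled partition functions are
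\[
H_n(x)=\sum_{\gamma\in\cD_n:\,X_n=x}w(\gamma),\qquad
B_n(x)=\sum_{\gamma\in\cT_n:\,X_n=x}w(\gamma),\qquad b_n=\bbE B_n,
\]
and $Z_n=\|H_n\|_1=e^{\xi n}\frD_n$. A path in $\cD_n$ of diameter at least $R$ charges at least $R$ sites, so
\begin{equation}\label{eq:crude}
\bar w(\gamma\in\cD_n:\diam\gamma\ge R)\le e^{\xi n}\rho^R .
\end{equation}

Let $\cA$ be the set of paths $\alpha\in\cD_T$, $T\ge1$, with no cut level in $[1,T-1]$. The bridges in $\cA$ are called \emph{irreducible}. The next lemma is a weak form of the separation of masses established in \cite{Fl,IVann,IVcrit}. We include a proof, since we need constants that are locally uniform up to $\lambda=\lambda_0$. The idea of sorting backtracks by the size of their range is taken from \cite{IVcrit}.

\begin{lem}\label{lem:gap}
$\bar w(\alpha\in\cA:\diam\alpha\ge R)\lesssim e^{-cR^{1/3}}$.
\end{lem}

\begin{proof}
Fix $N$ large and $h=\lceil N^{2/3}\rceil$. Let $f_n$ be the $\bar w$-mass of the paths in $\cD_N$ with no cut level in $[1,n]$. By \eqref{eq:ann}, $f_0\le C$. Suppose that $k=n+h\le N-2$, and decompose paths at level $k$.

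We first show that the paths whose link reaches $\cL_n$ have mass $\lesssim e^{-c\sqrt h}$. For those with a thin link, this follows from \eqref{eq:three}, \eqref{eq:ann} and Lemma \ref{lem:link}. Any other such path visits $r>Kh$ sites with levels in $[n,n')$, where $n'=\min(n+2h,N)$. Decompose it at level $n'-2$ instead, and also cut it at its first visit to $\cL_n$. This gives $\alpha_1\circ\alpha_2\circ\zeta\circ\gamma'$, with $\alpha_1\in\cD_n$ and $r\ge r_1(\zeta)$. Its mass is at most
\[
\bar w(\alpha_1)\,e^{2\xi h}\sfp(\alpha_2)\sfp(\zeta)\rho^r\,\bar w(\gamma')
\le e^{2\xi h}\rho^{Kh/2}\,\bar w(\alpha_1)\sfp(\alpha_2)\kappa(\zeta)\bar w(\gamma').
\]
If $K$ is a large enough constant, the sum of these terms is $\lesssim e^{-h}$.

Now let $\alpha\circ\zeta\circ\gamma'$ be counted in $f_k$, with a link that does not reach $\cL_n$. Then $\alpha$ itself has no cut level in $[1,n]$. Replace $\zeta$ by two upward steps. The new path has no cut level in $[1,n]$, it has the cut level $k$, and its mass is at least $c\,\bar w(\alpha)\bar w(\gamma')$. Its preimages have total mass $\lesssim\bar w(\alpha)\bar w(\gamma')$. Consequently
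\[
f_{n+h}\le C(f_n-f_{n+h})+Ce^{-c\sqrt h},\qquad\text{so that}\qquad
f_{n+h}\le\tfrac{C}{C+1}f_n+e^{-c\sqrt h}.
\]
By iteration, $\bar w(\cA\cap\cD_N)=f_{N-1}\lesssim e^{-cN^{1/3}}$. Use this bound for spans $N>\eps R$ and \eqref{eq:crude} for spans $N\le\eps R$, with $\eps$ small.
\end{proof}

Annealed weights factorize at cut levels. Hence $\|b_n\|_1$ is the renewal sequence generated by the irreducible bridges. It is bounded away from $0$ and $\infty$, so $\bar w$ is a probability on irreducible bridges. Let $\mu$ be their mean span. Let $\Gamma$ be an infinite concatenation of independent irreducible bridges, and write $\bfE$ for its expectation. Then $b_n(x)$ is the probability that $n$ is a cut level of $\Gamma$ and $X_n=x$. The span is aperiodic and has all moments, so the renewal theorem with a rate \cite{Li} gives
\begin{equation}\label{eq:ren}
\bigl|\,\|b_n\|_1-1/\mu\,\bigr|\lesssim(1+n)^{-1}.
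\end{equation}
By symmetry, the transverse displacement of an irreducible bridge is centered and has covariance $\mu\sigma^2\mathrm{Id}$ for some $\sigma^2>0$. Donsker's theorem, the law of large numbers for the spans and Lemma \ref{lem:gap} imply
\begin{equation}\label{eq:donsker}
X^{(N)}(\Gamma)\Rightarrow\sfB .
\end{equation}
We also have
\begin{equation}\label{eq:sup}
\|b_n\|_\infty\lesssim(1+n)^{-d/2}.
\end{equation}
Indeed, call an irreducible bridge elementary if it consists of at most one horizontal step followed by one upward step. Condition on which pieces of $\Gamma$ are elementary, and on all the other pieces. This determines the cut levels. If $n$ is one of them, then $X_n$ is a constant plus a lazy simple random walk, with one step for each elementary piece below $\cL_n$. Since the span has all moments, there are at least $cn$ such pieces outside an event of probability $O(n^{-d/2})$. This proves \eqref{eq:sup}.

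Let $\bfP$ be the finite measure on infinite paths $\alpha\circ\Gamma$, where $\alpha\in\cA$ has weight $\bar w(\alpha)$. We count $\alpha$ as the first piece of the path, and write $\bfP(f)$ for integrals. The law of $\Gamma$ is the restriction of $\bfP$ to the paths which never go below level $0$. For $\delta\in\cD_T$, $T\ge1$, the paths which begin with $\delta$ and have the cut level $T$ have mass $\bar w(\delta)$, and their continuation is distributed as $\Gamma$. By Lemma \ref{lem:gap},
\begin{gather}
\bfP\bigl(\text{one of the first $N$ pieces has diameter}>N^{1/3}\bigr)\lesssim e^{-cN^{1/9}},\label{eq:pieces}\\
\bfP\Bigl(\max_{0\le i\le l}|X_{a+i}-X_a|^4\Bigr)\lesssim l^2\qquad(a,l\ge0).\label{eq:four}
\end{gather}
To see \eqref{eq:four}, note that the piece ending at the first cut level above $a$ has a diameter whose fourth moment is bounded uniformly in $a$. At most $l$ further pieces are involved. They are i.i.d., and Doob's inequality applies to their centered displacements.

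\subsection{The martingale of an infinite polymer}
For a bounded function $f$ of the infinite path, define
\[
M_k(f)=\int\bfP(d\gamma)\,f(\gamma)\prod_{z\text{ of level}<k}\frac{\eta_z^{\ell_\gamma(z)}}{\sfm(\ell_\gamma(z))},\qquad
\Delta_k(f)=M_{k+1}(f)-M_k(f).
\]
This is an $(\cF_k)$-martingale. We write $M_k=M_k(1)$. We write $M_k^+$ when $f$ is the indicator that the path never goes below level $0$; thus $M_0^+=1$.

Say that $f$ is \emph{determined at level $k$} if it only depends on the path up to its first visit to $\cL_k$. In that case, let $H_k[f](x)$ and $Z_k(f)$ be the sums defining $H_k(x)$ and $Z_k$, with $f(\gamma)$ inserted. If $\cC_k$ is the event that $k$ is a cut level, then
\begin{equation}\label{eq:ZM}
Z_k(f)=M_k(f\1_{\cC_k}).
\end{equation}
In particular, $Z_k(f)\le M_k(f)$ and $\bbE Z_k(f)\le\bfP(f)$ for $f\ge0$. For a finite path $\delta$, put $\bar f(\delta)=\bfE f(\delta\circ\Gamma)$.

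\begin{lem}\label{lem:incr}
Let $g\ge0$ be a function on $\cD_k$ such that $|\bar f(\alpha\circ\alpha')|\le g(\alpha)(\diam\alpha')^{3/4}$ for all $\alpha\in\cD_k$ and $\alpha'\in\cA$. Then, for $1\le p\le2$,
\[
|M_k(f)|+|M_{k+1}(f)|\lesssim Z_k(g),\qquad
\bbE\bigl(|\Delta_k(f)|^p\mid\cF_k\bigr)\lesssim\|H_k[g]\|_p^p .
\]
\end{lem}

\begin{proof}
Cut the infinite path at its first visit to $\cL_k$ and at its first cut level above $k$. This gives
\begin{equation}\label{eq:rep}
M_{k+1}(f)=\sum_{\alpha\in\cD_k}\sum_{\alpha'\in\cA}\bbE\bigl(w(\alpha\circ\alpha')\mid\cF_{k+1}\bigr)\bar f(\alpha\circ\alpha').
\end{equation}
The conditional expectation lies in $[0,w(\alpha)\pi(\alpha')]$, where $\pi(\alpha')$ is the value of $\bar w(\alpha')$ when $\eta$ is replaced by $1$ on all levels $\le0$. We claim that
\[
G(u)=\sum_{\alpha'\in\cA:\,(u,0)\in\alpha'}\pi(\alpha')(\diam\alpha')^{3/4}
\]
is summable over $u\in\bbZ^d$. A path of span $1$ becomes a link with $r_1=1$ when an upward step is appended, so Lemma \ref{lem:link} takes care of these paths. Otherwise, decompose at level $0$ to get $\alpha'=\zeta\circ\gamma'$ and $\pi(\alpha')\lesssim\kappa(\zeta)\bar w(\gamma')$. Only $\zeta$ visits $\cL_0$. Let $h$ be the highest level of $\zeta$. A cut level of $\gamma'$ above $h$ is also one of $\alpha'$. Hence $\gamma'$ is either trivial, or a realization of $\Gamma$ started at level $2$ and stopped at its first cut level above $h$. It then has at most $h$ pieces. Given $\zeta$, the sum of $\bar w(\gamma')(\diam\alpha')^{3/4}$ is therefore $\lesssim(\diam\zeta)^{3/4}$, and the claim follows from Lemma \ref{lem:link}.

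The bound on $M_{k+1}(f)$ is now clear, and conditioning on $\cF_k$ gives the one on $M_k(f)$. Given $\cF_k$, a term of \eqref{eq:rep} depends on $\eta_{(y,k)}$ only if the translate of $\alpha'$ visits $(y,k)$. So changing this variable changes $M_{k+1}(f)$ by at most $(H_k[g]*G)(y)$. Conclude by \eqref{eq:vbe} and Young's inequality.
\end{proof}

In particular,
\begin{equation}\label{eq:comp}
Z_k\le M_k,\qquad M_k+M_{k+1}\lesssim Z_k,\qquad
\|B_k\|_1\le M_k^+,\qquad M_k^++M_{k+1}^+\lesssim\|B_k\|_1 .
\end{equation}
The terms of \eqref{eq:rep} in which $\alpha'$ is a single upward step give two lower bounds:
\begin{equation}\label{eq:lower}
M_{k+1}\ge c\sum_xH_k(x)\eta_{(x,k)},\qquad
\operatorname{Var}(M_{k+1}^+\mid\cF_k)\ge c\|B_k\|_2^2 .
\end{equation}
For the second one, note that every term of $M_{k+1}^+$ is a nonnegative multiple of a monomial in the variables of level $k$. Thus the conditional covariance of $M_{k+1}^+$ with $\eta_{(x,k)}$ is at least $cB_k(x)$, and Bessel's inequality applies.

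\subsection{The moment exponent}
For $p>0$, set
\[
a_n(p)=\sum_x\bbE B_n(x)^p,\qquad U_N(p)=\sum_{n=0}^Na_n(p).
\]
For $p\ge1$ we have
\begin{equation}\label{eq:super}
\bbE\bigl(\|B_{n+m}\|_p^p\mid\cF_n\bigr)\ge a_m(p)\|B_n\|_p^p,\qquad
\|B_{n+1}\|_p\le e^\xi\|B_n\|_p .
\end{equation}
The first inequality follows by concatenating bridges and using the superadditivity of $t^p$. The second holds because $B_{n+1}$ is at most $e^\xi$ times the convolution of $B_n$ with the hitting distribution of $\cL_1$. Define
\[
q=\sup\{p\ge1:a_n(p)\le1\text{ for all }n\}\in[1,\infty].
\]
Each $a_n$ is continuous and log-convex on $[1,\infty)$, and $a_n(1)\le1$. Hence $a_n(p)\le1$ for all $n$ and all finite $p\in[1,q]$. For $p>q$, the sequence $a_n(p)$ is supermultiplicative and exceeds $1$ somewhere, so it grows exponentially. Finally,
\begin{equation}\label{eq:moment}
\bbE Z_{n+2}^p\lesssim\bbE\|B_n\|_1^p\lesssim U_n(p),\qquad1\le p\le2 .
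\end{equation}
The first bound is \eqref{eq:three} at level $0$ together with Minkowski's inequality. The second is Lemma \ref{lem:incr} for $M^+$ together with the von Bahr--Esseen inequality.

\section{Proofs}

\subsection{The key estimates}
All four theorems rest on the following statement, which is proved in Section \ref{sec:key}.

\begin{prop}\label{prop:key}\leavevmode
\begin{enumerate}
\item If $q=1$, there is $\theta\in(0,1)$ such that $\bbE Z_N^\theta\lesssim e^{-cN}$.
\item If $q>1$, then $q\ge1+2/d$, and $\sup_N\bbE Z_N^p<\infty$ for all $p<1+2/d$.
\item For a given law of $V$, the set $\{(\lambda,\beta):q>1+2/d\}$ is relatively open.
\end{enumerate}
\end{prop}

In the rest of this subsection we assume $q>1$, and turn the moment bound into almost sure estimates. Let
\[
R_k=1+(k+1)^{-1/2}\max_{i\le k}|X_i| .
\]

\begin{lem}\label{lem:energy}
$\sum_k\|H_k[R_k]\|_2^2<\infty$, $\bbP$-a.s.
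\end{lem}

\begin{proof}
Put $J_n=\bbE(\|B_n\|_2^2/\|B_n\|_1)$ for $n\ge0$, and $J_{-1}=J_{-2}=1$. The function $\Phi(t)=t\log t$ has second derivative $1/t$. So \eqref{eq:comp} and \eqref{eq:lower} give
\[
\bbE\Phi(M_{n+1}^+)-\bbE\Phi(M_n^+)\ge cJ_n .
\]
By Proposition \ref{prop:key}(2), $M^+$ is bounded in $L^p$ for some $p>1$. Hence $\sum_nJ_n<\infty$.

Next let $0\le l\le k$, and let $g\ge0$ be determined at level $k-l$. We claim that
\begin{equation}\label{eq:restart}
\bbE\bigl(\|H_k[g]\|_2^2/Z_k\bigr)\lesssim\bfP(g^2)\,J_{l-2}.
\end{equation}
For $l<2$, use $\|H_k[g]\|_2^2\le Z_k(g)^2\le Z_kZ_k(g^2)$. For $l\ge2$, decompose at level $k-l$. Let $\delta=\alpha\circ\zeta$ run over the initial parts which occur, and let $B^\delta$ be the copy of $B_{l-2}$ started at the end of $\delta$. Then $H_k[g]=\sum_\delta w(\delta)g(\alpha)B^\delta$ and $Z_k=\sum_\delta w(\delta)\|B^\delta\|_1$. By the triangle and Cauchy--Schwarz inequalities,
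\[
\|H_k[g]\|_2^2\le Z_k\sum_\delta w(\delta)g(\alpha)^2\,\frac{\|B^\delta\|_2^2}{\|B^\delta\|_1}.
\]
Bounding $w(\delta)$ as in \eqref{eq:three} and using independence proves \eqref{eq:restart}.

For a sequence $g=(g_k)$ with $g_k\ge0$ determined at level $k$, set
\[
\cN(g)^2=\sum_k\bbE\bigl(\|H_k[g_k]\|_2^2/Z_k\bigr).
\]
The functional $\cN$ is monotone and countably subadditive. By \eqref{eq:restart} with $l=k$, $\cN(1)<\infty$. For $i\ge0$, let $l_i=\lfloor2^{-i}k\rfloor$ and
\[
O_{k,i}=(k+1)^{-1/2}\max_{k-l_i\le j\le k-l_{i+1}}|X_j-X_{k-l_i}| .
\]
Since $t\le2^{-i/4}+2^{i/4}t^2$ for $t\ge0$, we have $R_k\le C+\sum_i2^{i/4}O_{k,i}^2$. The variable $O_{k,i}$ is determined at level $k-l_{i+1}$, and $\bfP(O_{k,i}^4)\lesssim4^{-i}$ by \eqref{eq:four}. As $k$ varies, $l_{i+1}$ takes each value $2^{i+1}$ times. Thus
\[
\cN\bigl(2^{i/4}O_{\cdot,i}^2\bigr)^2\lesssim2^{i/2}\,4^{-i}\,2^{i+1}\sum_{l\ge0}J_{l-2}\lesssim2^{-i/2}.
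\]
It follows that $\cN(R)<\infty$. This proves the lemma, since $\sup_kZ_k\le\sup_kM_k<\infty$ a.s.
\end{proof}

\begin{lem}\label{lem:array}
Let $f_j$ be bounded functions, and let $0\le n_j\le n_j'$ be integers. Suppose that
\[
\bbE\bigl(\Delta_k(f_j)^2\mid\cF_k\bigr)\le c_{j,k}\|H_k[R_k]\|_2^2\qquad(n_j\le k<n_j'),
\]
with deterministic $c_{j,k}$ such that $\sup_k\sum_{j:\,n_j\le k<n_j'}c_{j,k}<\infty$. Then, $\bbP$-a.s.,
\[
\max_{n_j\le k\le n_j'}|M_k(f_j)-M_{n_j}(f_j)|\longrightarrow0\qquad(j\to\infty).
\]
\end{lem}

\begin{proof}
Let $\tau$ be the first $n$ with $\sum_{k\le n}\|H_k[R_k]\|_2^2>u$, and replace $\Delta_k(f_j)$ by $\Delta_k(f_j)\1_{\{k<\tau\}}$. By Doob's inequality, the second moments of the resulting maxima have a sum over $j$ of at most $Cu$. So the claim holds a.s.\ on $\{\tau=\infty\}$. By Lemma \ref{lem:energy}, the probability of this event tends to $1$ as $u\to\infty$.
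\end{proof}

Our first application removes the effect of the arrival hyperplane.

\begin{lem}\label{lem:bdry}
Let $f_N$ be uniformly bounded and determined at level $n_N$, where $N-n_N\to\infty$. Then $Z_N(f_N)-M_N(f_N)/\mu\to0$, $\bbP$-a.s.
\end{lem}

\begin{proof}
By \eqref{eq:ZM}, the difference equals $M_N(F_N)$, where $F_N=f_N(\1_{\cC_N}-1/\mu)$. Let $n_N\le k<N$ and $\alpha\in\cD_k$, and let $\alpha'\in\cA$ have span $T$. Setting $b_i=0$ for $i<0$, we get from \eqref{eq:ren}
\[
|\bar F_N(\alpha\circ\alpha')|=|f_N(\alpha)|\,\bigl|\,\|b_{N-k-T}\|_1-1/\mu\,\bigr|\lesssim\Bigl(\frac T{N-k}\Bigr)^{3/4}.
\]
Thus Lemma \ref{lem:incr} applies with the constant function $g=C(N-k)^{-3/4}$. It shows that $|M_{n_N}(F_N)|\lesssim(N-n_N)^{-3/4}\sup_kZ_k\to0$. It also verifies the hypothesis of Lemma \ref{lem:array}, with $n_N'=N$ and $c_{N,k}=C(N-k)^{-3/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}
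If $q=1$, then (S) follows from Proposition \ref{prop:key}(1), Markov's inequality and the Borel--Cantelli lemma.

Let $q>1$, and let $M_\infty$ be the limit of the nonnegative martingale $M_k$. Lemma \ref{lem:bdry} with $f_N=1$ and $n_N=0$ shows that $Z_N\to M_\infty/\mu$ a.s. By Proposition \ref{prop:key}(2), the convergence also holds in $L^p$ for $p<1+2/d$. Since $\bbE Z_N\ge c$, the ratio $\frD_N/\bfD_N=Z_N/\bbE Z_N$ converges in the same senses to $\frd=M_\infty/\bbE M_\infty$. In particular (S) fails.

If $0\notin\Cl$, then $Z_N=0$ for large $N$, and so $\frd=0$. For the converse, note that by ergodicity there is a.s.\ a site $z=(x,n)$ with $\frd\circ\theta_z>0$. This site lies in $\Cl$. If $0\in\Cl$, there is a finite path $\gamma$ from $0$ to $z$ with $w(\gamma)>0$. As in \cite{IV}, we then have $Z_N\ge w(\gamma)\,Z_{N-n}\circ\theta_z$ for large $N$, and therefore $\frd>0$.\qed

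\medskip
Together with Proposition \ref{prop:key}(2), the proof gives an exact criterion:
\begin{equation}\label{eq:criterion}
\text{(W) holds}\iff a_n(1+2/d)\le1\ \text{ for all }n .
\end{equation}

\subsection{Proof of Theorem \ref{thmB}}
Let $F$ be a bounded Lipschitz function on $C([0,1],\bbR^d)$. Fix $\eps\in(0,1/10)$, and put
\[
N_j=\lceil(1+\eps)^j\rceil,\qquad f_j=F(X^{(N_j)})-\bfE F\bigl(X^{(N_j)}(\Gamma)\bigr).
\]
Consider $\delta=\alpha\circ\alpha'$ with $\alpha\in\cD_k$ and $\alpha'\in\cA$. Let $D=\diam\alpha'$, and let $T\le(k+1)D$ be the span of $\delta$. For every $i$,
\[
|X_i(\delta\circ\Gamma)-X_i(\Gamma)|\le2\sqrt{k+1}\,R_k(\alpha)D+|X_i(\Gamma)-X_{(i-T)^+}(\Gamma)| .
\]
Suppose that $T\le N_j$. By \eqref{eq:four} on blocks of length $2T$, the maximum of the last term over $i\le N_j$ has fourth moment $\lesssim N_jT$. Since $F$ is bounded and $\min(1,t)\le\sqrt t$, it follows that
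\[
|\bar f_j(\delta)|\lesssim\Bigl(\frac{k+1}{N_j}\Bigr)^{1/4}(R_k(\alpha)D)^{1/2}+\Bigl(\frac T{N_j}\Bigr)^{1/4}
\lesssim\Bigl(\frac{k+1}{N_j}\Bigr)^{1/4}R_k(\alpha)D^{3/4}.
\]
For $T>N_j$ the same bound is trivial. Lemma \ref{lem:incr} now gives $|M_0(f_j)|\lesssim N_j^{-1/4}$. It also verifies the hypothesis of Lemma \ref{lem:array}, with $n_j=0$, $n_j'=2N_j$ and $c_{j,k}=C((k+1)/N_j)^{1/2}$. In view of \eqref{eq:donsker}, we obtain, $\bbP$-a.s.,
\begin{equation}\label{eq:geom}
\max_{N_j/2\le k\le2N_j}\bigl|M_k\bigl(F(X^{(N_j)})\bigr)-M_\infty EF(\sfB)\bigr|\longrightarrow0 .
\end{equation}

Given a large $N$, choose $j$ with $N_{j+1}\le N<N_{j+2}$. Then $N-N_j\to\infty$ and $N_j\ge(1-3\eps)N_{j+2}$. By Lemma \ref{lem:bdry} and \eqref{eq:geom},
\[
Z_N\bigl(F(X^{(N_j)})\bigr)\longrightarrow\mu^{-1}M_\infty EF(\sfB)\qquad\bbP\text{-a.s.}
\]
To replace $N_j$ by $N$, introduce the bounded Lipschitz function
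\[
G_\eps(\psi)=1\wedge\sup_{s,s'\in[1-3\eps,1]}\ \sup_{t\le1}\Bigl|\frac{\psi(st)}{\sqrt s}-\frac{\psi(s't)}{\sqrt{s'}}\Bigr| .
\]
On infinite paths, $|F(X^{(N)})-F(X^{(N_j)})|\le C_FG_\eps(X^{(N_{j+2})})$, where $C_F$ depends only on $F$. By \eqref{eq:ZM}, and by \eqref{eq:geom} applied to $G_\eps$,
\[
\limsup_NZ_N\bigl(|F(X^{(N)})-F(X^{(N_j)})|\bigr)\le C_FM_\infty EG_\eps(\sfB).
\]
The right-hand side vanishes as $\eps\to0$. Hence $Z_N(F(X^{(N)}))\to\mu^{-1}M_\infty EF(\sfB)$ a.s.

Divide by $Z_N$, and let $F$ run over a countable convergence-determining family. This gives the invariance principle on $\{M_\infty>0\}=\{0\in\Cl\}$. Taking expectations before dividing, which is allowed by uniform integrability, shows that the annealed polymer has the same limit. Finally, each portion between the first visits to two consecutive levels lies within a single piece. The last claim of the theorem therefore follows from \eqref{eq:pieces}, \eqref{eq:ZM} and the Borel--Cantelli lemma.\qed

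\subsection{Proof of Theorem \ref{thmC}}
We have $I_n=\|H_n\|_2^2/Z_n^2$ and $R_n\ge1$, so the first claim follows from Lemma \ref{lem:energy}.

For the second we use the Doob decomposition of $\log M_n$, as in \cite{CH,CSY}. Let $\varrho_n=M_{n+1}/M_n$. By \eqref{eq:comp}, \eqref{eq:lower} and Lemma \ref{lem:incr},
\[
c\sum_x\mu_n^\omega(X_n=x)\,\eta_{(x,n)}\le\varrho_n\le C,\qquad
\bbE\bigl((\varrho_n-1)^2\mid\cF_n\bigr)\lesssim I_n .
\]
Jensen's inequality and $\bbE V^2<\infty$ give $\bbE((\log\varrho_n)^2\mid\cF_n)\le C$. Now $t-1-\log t\le C(t-1)^2+|\log t|\1_{\{t<1/2\}}$ for $t>0$. By the Cauchy--Schwarz and Chebyshev inequalities, $\bbE(-\log\varrho_n\mid\cF_n)\lesssim\sqrt{I_n}$. The strong law for martingales then yields
\[
-\log M_N\le C\sum_{n<N}\sqrt{I_n}+o(N)\qquad\bbP\text{-a.s.}
\]
Under (S), the left-hand side is eventually at least $cN$. The Cauchy--Schwarz inequality completes the proof.\qed

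\subsection{Proof of Theorem \ref{thmD}}\label{sub:D}
The constants in \eqref{eq:ann} depend only on $d$ and $\rho$, and they are locally uniform in $\rho\in(0,1)$. Thus $\xi$ is a locally uniform limit of the continuous functions $-\frac1n\log\bfT_n$ of $(\lambda,\beta)$. By dominated convergence, each $a_n(p)$ with $p\ge1$ is continuous in $(\lambda,\beta)$ as well. Closedness follows from \eqref{eq:criterion}.

At a boundary point we must have $q=1+2/d$, by Proposition \ref{prop:key}(3). For $p>1+2/d$, the sequence $\bbE Z_N^p\ge a_N(p)$ then grows exponentially.\qed

\section{Moment estimates at arbitrary disorder}\label{sec:key}

\subsection{Proof of Proposition \ref{prop:key}(1)}
We adapt the argument of \cite{JL1}, which combines the fractional moment criterion of \cite{CV} with the size-biased environment of \cite{Bi}.

Put $\hat\kappa(x)=\sum_{\zeta:\,\zeta^\perp=x}\kappa(\zeta)$, and fix $\theta\in(0,1)$ with $3\theta>4d(1-\theta)$. Lemma \ref{lem:link} and H\"older's inequality give $\sum_x\hat\kappa(x)^\theta<\infty$. In \eqref{eq:three}, group the links according to their endpoints. The subadditivity and concavity of $t^\theta$ then yield
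\[
a_{n+m+2}(\theta)\le C_\theta\,a_n(\theta)a_m(\theta),\qquad \bbE Z_{n+2}^\theta\le C_\theta\,a_n(\theta).
\]
Each $a_n(\theta)$ is finite by \eqref{eq:crude}. It is therefore enough to prove that $\liminf_Na_N(\theta)=0$.

Fix $\eps>0$ so small that $(1-\theta)(\frac1{3\eps}-2d-2)>2d$. Since $q=1$, there is $m$ with $a:=a_m(1+\eps)>1$. Let $k$ be large, and put $s=km$ and $Y=\|B_s\|_1$. Then $\bbE Y^{1+\eps}\ge a^k$ and $Y\le e^{\xi s}$. Splitting $[1,e^{\xi s}]$ into $O(s)$ dyadic intervals, we find $u\ge1$ with $u^\eps\,\bbE(Y;Y\ge u)\ge a^{k/2}$. As $\bbE Y\le1$, the number $u$ is exponentially large in $k$. With $N=\lceil u^{3\eps}\rceil$, we thus have
\begin{equation}\label{eq:spot}
s\le N^{1/3},\qquad \bbE(Y;Y\ge u)\ge N^{-1/3}.
\end{equation}
Let $G\in\cF_N$ be the event that $Y\circ\theta_{(x,n)}\ge u$ for some $|x|\le N^2$ and $0\le n\le N-s$. By Markov's inequality, $\bbP(G)\lesssim N^{2d+2-1/(3\eps)}$.

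Define a law $\bbQ$ as follows. Sample $\Gamma$. Given $\Gamma$, sample the $\eta_z$ independently, with densities $\eta_z^{\ell_\Gamma(z)}/\sfm(\ell_\Gamma(z))$ with respect to $\bbP$. For $A\in\cF_n$,
\[
\bbE(\|B_n\|_1;A)=\bbQ(\cC_n\cap A)\le\bbQ(A).
\]
Attach to each irreducible piece the environment of the slab which it crosses, seen from its starting point. Under $\bbQ$ these pairs are i.i.d.

Let $T_0=0$, and let $T_{i+1}$ be the first cut level $\ge T_i+s$. Say that trial $i$ succeeds if $Y\circ\theta_{(X_{T_i},T_i)}\ge u$. The trials are independent, and by \eqref{eq:spot} each succeeds with probability at least $N^{-1/3}$. Off the event in \eqref{eq:pieces}, we have $T_i+s\le N$ and $|X_{T_i}|\le N^2$ for all $i<\lfloor N^{2/3}/2\rfloor$. A success in one of these trials then implies $G$. Hence $\bbQ(G^c)\lesssim e^{-cN^{1/9}}$.

H\"older's inequality on $G$ and Jensen's inequality on $G^c$ give $\bbE\|B_N\|_1^\theta\le\bbP(G)^{1-\theta}+\bbQ(G^c)^\theta$. Using \eqref{eq:crude} for distant endpoints, we obtain
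\[
a_N(\theta)\lesssim N^{2d}\bigl(\bbP(G)^{1-\theta}+\bbQ(G^c)^\theta\bigr)+\sum_{|x|>N^2}\bigl(e^{\xi N}\rho^{|x|}\bigr)^\theta .
\]
By the choice of $\eps$, this tends to $0$ as $k\to\infty$.\qed

\subsection{Stopped partition functions}
In this subsection $1<q<\infty$. For $v\ge1$, let
\[
\tau_v=\inf\{n:\|B_n\|_q>v\}.
\]
The next lemma uses both sides of the definition of $q$. The bound at order $q$ controls $B_{\tau_v}$. The exponential growth at an order $r>q$ shows that this last value controls the sum over all earlier levels.

\begin{lem}\label{lem:stop}
For every $r>q$ there is $C_r<\infty$ such that, for all $v\ge1$,
\[
\bbP(\tau_v<\infty)\le v^{-q},\qquad \bbE\sum_{n<\tau_v}\|B_n\|_r^r\le C_r\,v^{r-q}.
\]
\end{lem}

\begin{proof}
Fix $N\ge1$ and put $\tau=\tau_v\wedge N\ge1$. We first show that
\begin{equation}\label{eq:line}
\bbE\|B_\tau\|_q^q\le1 .
\end{equation}
For sites $z$ and $z'=z+(x,n)$ with $n\ge1$, let $Q(z,z')=(\1_{\{\tau=n\}}B_n(x))\circ\theta_z$. This variable only depends on the levels from that of $z$ up to, but excluding, that of $z'$. In a given environment, there is at most one way to write a bridge as a concatenation of $k$ bridges such that the one starting at $z$ has span $\tau\circ\theta_z$. By the superadditivity of $t^q$, with $z_0=0$,
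\[
\sum_{z_1,\dots,z_k}\prod_{i=1}^kQ(z_{i-1},z_i)^q\le\sum_{n=1}^{kN}\|B_n\|_q^q .
\]
The factors in each product are independent. Taking expectations gives $(\bbE\|B_\tau\|_q^q)^k\le kN$, and \eqref{eq:line} follows as $k\to\infty$. In particular $\bbP(\tau_v\le N)\le v^{-q}$, which proves the first claim.

Let $Y_n=\|B_n\|_r^r$, and choose $m$ with $a_m(r)>1$. Since $\{n<\tau\}\in\cF_n$, the two inequalities in \eqref{eq:super} give
\[
a_m(r)\,\bbE\sum_{n<\tau}Y_n\le\bbE\sum_{n<\tau}Y_{n+m}\le\bbE\sum_{n<\tau}Y_n+me^{r\xi m}\,\bbE Y_\tau .
\]
All these terms are finite. Moreover $\|B_\tau\|_r\le\|B_\tau\|_q\le e^\xi v$, so \eqref{eq:line} implies $\bbE Y_\tau\le(e^\xi v)^{r-q}$. Rearrange, and let $N\to\infty$.
\end{proof}

If $q<2$, we may take $r=2$ and bound the quadratic variation of $M^+$ directly. Larger values of $q$ need more work. The first step is a polynomial bound.

\begin{lem}\label{lem:count}
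For $1<p<q$, we have $U_N(p)\le N^{\frac{q-p}{q-1}+o(1)}$ as $N\to\infty$.
\end{lem}

\begin{proof}
For an event $A$ and $r>p$, H\"older's inequality gives
\begin{equation}\label{eq:holder}
\bbE(\|B_n\|_p^p;A)\le\bbE(\|B_n\|_r^r;A)^{\frac{p-1}{r-1}}\,\bbE(\|B_n\|_1;A)^{\frac{r-p}{r-1}}.
\end{equation}
Let $v=N^K$ and $s=\min(q,2)$. By \eqref{eq:moment}, $\bbE\|B_n\|_1^s\lesssim N$ for $n\le N$. Lemma \ref{lem:stop} then shows that $\bbE(\|B_n\|_1;\tau_v<\infty)\lesssim N^{1/s-Kq(1-1/s)}$. By \eqref{eq:holder} with $r=q$, we can fix $K$ so large that $\{\tau_v<\infty\}$ contributes $O(1)$ to $U_N(p)$.

On $\{\tau_v=\infty\}$, use \eqref{eq:holder} with $r>q$, and sum over $n$ by H\"older's inequality. Lemma \ref{lem:stop} gives
\[
U_N(p)\le C+\bigl(C_rN^{K(r-q)}\bigr)^{\frac{p-1}{r-1}}(N+1)^{\frac{r-p}{r-1}}.
\]
The claim follows, since $r$ can be taken arbitrarily close to $q$.
\end{proof}

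\subsection{Three replicas}
For $2<q<3$, Lemma \ref{lem:count} gives $U_N(2)=o(\sqrt N)$. We now reach the same conclusion for all larger $q$.

\begin{lem}\label{lem:three}
If $3\le q\le\infty$, then $\sum_na_n(2)^2<\infty$. In particular $U_N(2)=o(\sqrt N)$.
\end{lem}

\begin{proof}
By a triple we mean three bridges $\gamma^1,\gamma^2,\gamma^3$ with the same endpoints. Write $w_i=w(\gamma^i)$ and $\ell_i=\ell_{\gamma^i}(z)$. Give the triple the weight
\[
g=\frac{\bbE(w_1w_2)\,\bbE(w_1w_3)}{\bbE w_1},
\]
which is multiplicative under concatenation of triples. Let $G_n$ be the total weight of the triples of span $n$. By the Cauchy--Schwarz inequality and $\|b_n\|_1\le1$,
\[
G_n=\sum_{\gamma^1\in\cT_n}\frac1{\bbE w_1}\Bigl(\sum_{\gamma^2\in\cT_n:\,X_n(\gamma^2)=X_n(\gamma^1)}\bbE(w_1w_2)\Bigr)^2\ge a_n(2)^2 .
\]
On the other hand,
\[
\frac{\bbE(w_1w_2w_3)}g=\prod_z\frac{\sfm(\ell_1+\ell_2+\ell_3)\,\sfm(\ell_1)}{\sfm(\ell_1+\ell_2)\,\sfm(\ell_1+\ell_3)} .
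\]
Each factor is at least $1$, because $\eta^{\ell_2}$ and $\eta^{\ell_3}$ are nonnegatively correlated under the law tilted by $\eta^{\ell_1}$. At a site where $(\ell_1,\ell_2,\ell_3)=(0,1,1)$, the factor equals $1+\chi$, with $\chi=\operatorname{Var}(\eta_0)/\rho^2>0$.

Let the \emph{fork} be the triple of span $1$ in which $\gamma^1$ takes the steps $e_1,e_2,e_{d+1}$, while $\gamma^2$ and $\gamma^3$ take the steps $e_2,e_1,e_{d+1}$. Let $g_0>0$ be its weight. Say that a triple has a fork at level $j$ if it is the concatenation of a triple of span $j$, the fork, and another triple. Each such level contains a site with local times $(0,1,1)$. Therefore
\[
\bbE(w_1w_2w_3)\ge g\,(1+\chi)^{\#\{\text{fork levels}\}}=g\sum_{S\subseteq\{\text{fork levels}\}}\chi^{|S|}.
\]
Sum over all triples, cutting each at the forks in $S$. With $\hat G(t)=\sum_{n\ge0}t^nG_n$, we get for $0<t<1$
\[
\frac1{1-t}\ge\sum_nt^na_n(3)\ge\sum_{k\ge0}(\chi g_0t)^k\,\hat G(t)^{k+1}.
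\]
Hence $\chi g_0t\,\hat G(t)<1$. Letting $t\uparrow1$ gives $\sum_na_n(2)^2\le1/(\chi g_0)$. The last claim follows by applying the Cauchy--Schwarz inequality to a tail of this series.
\end{proof}

\subsection{A finite-size criterion}
For $1+2/d<p\le2$, put
\[
\nu(p)=\min\{d(p-1)/2-1,\ 1/2\}>0 .
\]
By \eqref{eq:sup}, $\|b_n\|_p^p\lesssim(1+n)^{-1-\nu(p)}$. The next lemma is in the spirit of the finite-size criterion for pinning models in \cite{DGLT}. Its proof expands a bridge from both ends; compare the two Sinai-type representations in \cite[Section 2.6]{IV}.

\begin{lem}\label{lem:crit}
Let $1+2/d<p\le2$. There is $\eps_0>0$, which can be chosen locally uniformly in $(\lambda,\beta)$, with the following property. If $U_N(p)<\eps_0N^{\nu(p)}$ for some $N\ge1$, then $\sum_na_n(p)<\infty$.
\end{lem}

\begin{proof}
We drop $p$ from the notation $a_n,U_N,\nu$. All the constants below come from Lemmas \ref{lem:link} and \ref{lem:gap} and from \eqref{eq:ann} and \eqref{eq:sup}. They depend only on $d$, $p$ and $\rho$, and are locally uniform in $\rho$.

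\emph{Step 1.} For every deterministic summable $\varphi\ge0$,
\begin{equation}\label{eq:conv}
\bbE\|B_n*\varphi\|_p^p\lesssim\sum_{k=0}^na_k\|b_{n-k}*\varphi\|_p^p .
\end{equation}
Fix $y$ and let $Y=(B_n*\varphi)(y)$. For $k\le n-2$, decompose the bridges at level $k$. Only the link charges sites of $\cL_k$. So changing $\eta_{(x,k)}$ changes $\bbE(Y\mid\cF_{k+1})$ by at most
\[
c_k(x,y)=C\sum_\zeta\kappa(\zeta)\sum_{u:\,(u,0)\in\zeta}B_k(x-u)\,(b_{n-k}*\varphi)(y-x+u-\zeta^\perp).
\]
Here we have used the pointwise bound $b_{n-k-2}\lesssim b_{n-k}$, obtained by appending two upward steps. The same estimate holds for $k=n-1$: the rest of the path, with one upward step appended, is then a link with $r_1=1$, and $b_0\lesssim b_1$.

Minkowski's inequality and Lemma \ref{lem:link} give
\[
\sum_{x,y}c_k(x,y)^p\lesssim\|B_k\|_p^p\,\|b_{n-k}*\varphi\|_p^p .
\]
Apply \eqref{eq:vbe} to each level and the von Bahr--Esseen inequality across levels, and sum over $y$. This proves \eqref{eq:conv}, since the mean $b_n*\varphi$ is accounted for by the term $k=0$.

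\emph{Step 2.} For all $n,m\ge0$,
\begin{equation}\label{eq:two}
a_{n+m+2}\lesssim\sum_{k=0}^n\sum_{l=0}^m\frac{a_ka_l}{(1+n-k+m-l)^{1+\nu}} .
\end{equation}
Let $\tilde B(x,y)$ be the total weight of the bridges from $(x,n+2)$ to $(y,n+m+2)$. Remove the last step of such a bridge, reverse the rest, reflect it through a point and append an upward step. This shows that, for each fixed $y$, the family $(\tilde B(x,y))_x$ has the law of $(B_m'(y-x))_x$, where $B_m'$ is a copy of $B_m$ independent of $B_n$.

Now decompose the bridges which contribute to $B_{n+m+2}(y)$ at level $n$. By \eqref{eq:three}, and by Minkowski's inequality in the variables of level $n+1$,
\[
\bbE B_{n+m+2}(y)^p\lesssim\bbE\bigl((B_n*\hat\kappa*B_m')(y)^p\bigr).
\]
Since $\hat\kappa$ is summable, $a_{n+m+2}\lesssim\bbE\|B_n*B_m'\|_p^p$. Apply \eqref{eq:conv} to $B_n$ given $B_m'$, and then to $B_m'$. As $b_i*b_j\le b_{i+j}$, we obtain \eqref{eq:two}.

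\emph{Step 3.} Let $N'=\lceil3N/2\rceil$. Each integer in $(N,N']$ can be written as $n+m+2$, with $0\le n,m\le N$, in at least $N/2$ ways. Summing \eqref{eq:two} over $n,m\le N$ therefore gives
\[
U_{N'}-U_N\lesssim\frac{U_N^2}N\sum_{0\le i,j\le N}(1+i+j)^{-1-\nu}\lesssim U_N^2N^{-\nu}.
\]
In terms of $t_N=U_NN^{-\nu}$, this implies
\[
U_{N'}\le(1+Ct_N)U_N,\qquad t_{N'}\le(2/3)^\nu(1+Ct_N)\,t_N .
\]
Choose $\eps_0$ with $(2/3)^\nu(1+C\eps_0)<1$. If $t_N<\eps_0$, then $t$ decays geometrically along the iterates of $N\mapsto N'$. The first inequality shows that $U$ stays bounded.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}(2) and (3)}
Suppose first that $1<q<2$. By Lemma \ref{lem:incr}, and by Lemma \ref{lem:stop} with $r=2$,
\[
\bbE(M_{N\wedge\tau_v}^+)^2\le1+C\,\bbE\sum_{n<\tau_v}\|B_n\|_2^2\lesssim v^{2-q}.
\]
Hence, uniformly in $N$,
\[
\bbP(\|B_N\|_1>v)\le\bbP(\tau_v<\infty)+\bbP(M_{N\wedge\tau_v}^+>v)\lesssim v^{-q}.
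\]
By \eqref{eq:moment}, $Z_N$ is bounded in $L^p$ for every $p<q$.

We still have to check that $q\ge1+2/d$ in this case. The variables $\|B_n\|_1$ are uniformly integrable. By \eqref{eq:ann}, \eqref{eq:four} and Lemma \ref{lem:stop}, there are thus $v$ and $R$ such that
\[
\bbE\Bigl(\sum_{|x|\le R\sqrt n}B_n(x);\ \tau_v=\infty\Bigr)\ge c\qquad\text{for all }n\ge1 .
\]
For $r>q$, H\"older's inequality then gives $\bbE(\|B_n\|_r^r;\tau_v=\infty)\ge cn^{-d(r-1)/2}$. The left-hand side is summable by Lemma \ref{lem:stop}, so $r>1+2/d$. This proves (2) when $q<2$.

Suppose now that $q>1+2/d$, which covers all $q\ge2$. We claim that $U_N(p)=o(N^{\nu(p)})$ for some $p\in(1+2/d,2]$. If $q>2$, take $p=2$. Then $\nu(2)=1/2$ because $d\ge3$, and the claim follows from Lemma \ref{lem:count} for $q<3$ and from Lemma \ref{lem:three} for $q\ge3$. If $q\le2$, apply Lemma \ref{lem:count} with $p<q$ so close to $q$ that $(q-p)/(q-1)<\nu(p)$.

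The hypothesis of Lemma \ref{lem:crit} therefore holds for some $N$. Thus $\sum_na_n(p)<\infty$, and \eqref{eq:moment} shows that the sequence $Z_n$ is bounded in $L^p$. This completes the proof of (2).

Finally, $U_N(p)$ is continuous in $(\lambda,\beta)$, as shown at the start of Section \ref{sub:D}. The hypothesis of Lemma \ref{lem:crit} thus holds on a neighborhood of the given parameters. There $a_n(p)$ is summable, so it does not grow exponentially, and $q\ge p>1+2/d$. This proves (3).\qed

\begin{thebibliography}{99}

\bibitem{vBE} B. von Bahr and C.-G. Esseen. Inequalities for the $r$th absolute moment of a sum of random variables, $1\le r\le2$. \emph{Ann. Math. Statist.} \textbf{36} (1965).

\bibitem{BT} Q. Berger and F. L. Toninelli. On the critical point of the random walk pinning model in dimension $d=3$. \emph{Electron. J. Probab.} \textbf{15} (2010).

\bibitem{Bi} M. Birkner. A condition for weak disorder for directed polymers in random environment. \emph{Electron. Commun. Probab.} \textbf{9} (2004).

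\bibitem{BS} M. Birkner and R. Sun. Annealed vs quenched critical points for a random walk pinning model. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} \textbf{46} (2010).

\bibitem{BK} R. M. Burton and M. Keane. Density and uniqueness in percolation. \emph{Comm. Math. Phys.} \textbf{121} (1989).

\bibitem{CH} P. Carmona and Y. Hu. On the partition function of a directed polymer in a Gaussian random environment. \emph{Probab. Theory Related Fields} \textbf{124} (2002).

\bibitem{CSY} F. Comets, T. Shiga and N. Yoshida. Directed polymers in a random environment: path localization and strong disorder. \emph{Bernoulli} \textbf{9} (2003).

\bibitem{CV} F. Comets and V. Vargas. Majorizing multiplicative cascades for directed polymers in random media. \emph{ALEA} \textbf{2} (2006).

\bibitem{CY} F. Comets and N. Yoshida. Directed polymers in random environment are diffusive at weak disorder. \emph{Ann. Probab.} \textbf{34} (2006).

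\bibitem{DGLT} B. Derrida, G. Giacomin, H. Lacoin and F. L. Toninelli. Fractional moment bounds and disorder relevance for pinning models. \emph{Comm. Math. Phys.} \textbf{287} (2009).

\bibitem{Fl} M. Flury. Coincidence of Lyapunov exponents for random walks in weak random potentials. \emph{Ann. Probab.} \textbf{36} (2008).

\bibitem{Io} D. Ioffe. Multidimensional random polymers: a renewal approach. arXiv:1412.0229.

\bibitem{IVann} D. Ioffe and Y. Velenik. Ballistic phase of self-interacting random walks. In \emph{Analysis and Stochastics of Growth Processes and Interface Models}. Oxford Univ. Press, 2008.

\bibitem{IV} D. Ioffe and Y. Velenik. Crossing random walks and stretched polymers at weak disorder. \emph{Ann. Probab.} \textbf{40} (2012).

\bibitem{IVcrit} D. Ioffe and Y. Velenik. Self-attractive random walks: the case of critical drifts. \emph{Comm. Math. Phys.} \textbf{313} (2012).

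\bibitem{IVclt} D. Ioffe and Y. Velenik. An almost sure CLT for stretched polymers. \emph{Electron. J. Probab.} \textbf{18} (2013).

\bibitem{Ju} S. Junk. Fluctuations of partition functions of directed polymers in weak disorder beyond the $L^2$-phase. arXiv:2202.02907.

\bibitem{JL1} S. Junk and H. Lacoin. Strong disorder and very strong disorder are equivalent for directed polymers. arXiv:2402.02562.

\bibitem{JL3} S. Junk and H. Lacoin. The tail distribution of the partition function for directed polymers in the weak disorder phase. arXiv:2405.04335.

\bibitem{JL2} S. Junk and H. Lacoin. Coincidence of critical points for directed polymers for general environments and random walks. arXiv:2502.04113.

\bibitem{Li} T. Lindvall. \emph{Lectures on the Coupling Method}. Wiley, 1992.

\bibitem{Sz} A.-S. Sznitman. \emph{Brownian Motion, Obstacles and Random Media}. Springer, 1998.

\bibitem{Ze} M. P. W. Zerner. Directional decay of the Green's function for a random nonnegative potential on $\bbZ^d$. \emph{Ann. Appl. Probab.} \textbf{8} (1998).

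\bibitem{Zy1} N. Zygouras. Lyapounov norms for random walks in low disorder and dimension greater than three. \emph{Probab. Theory Related Fields} \textbf{143} (2009).

\bibitem{Zy2} N. Zygouras. Strong disorder in semidirected random polymers. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} \textbf{49} (2013).

\end{thebibliography}

\end{document}
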